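\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\def\demo{\noindent{\bf Proof .-} }
\def\ord{\operatorname{ord}}
\def\Spec{\operatorname{Spec}}
\def\p{\mathfrak p}
\def\m{\mathfrak m}
\begin{document}

\begin{center}
{\Large\bf\textsc{Two-dimensional prime ideals of power series rings as
set-theoretic complete intersections}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip.5truecm

\noindent{\bf Abstract} We prove that, over an algebraically closed field of
positive characteristic, every irreducible formal surface germ of codimension
at least three is a set-theoretic complete intersection, whatever its
singularities.

\section*{Introduction and Preliminaries}

For an ideal $I$ of a Noetherian ring, the {\it arithmetical rank} ara\,$I$ is
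the least number of generators of an ideal with the same radical as $I$. By
Krull's theorem it is at least the height of $I$, and $I$ is a {\it
set-theoretic complete intersection} when the two numbers agree. Throughout,
$K$ is an algebraically closed field of characteristic $p>0$, and $q,q'$ denote
powers of $p$. We study the prime ideals $P$ of $R=K[[t_1,\dots,t_N]]$ with
$\dim R/P=2$.

Cowsik and Nori \cite{CN} proved that affine curves in characteristic $p$ are
set-theoretic complete intersections. For surfaces there is an obstruction: the
punctured spectrum must be connected \cite{H1}. It does not affect prime ideals,
and neither does local cohomology, since $H^i_P(R)=0$ for $i>N-2$ \cite{PS}. So
one asks whether ara\,$P=N-2$ for every such $P$; see \cite{L1} for a survey of
problems of this kind. The positive results that we know of concern special
surfaces: cones over monomial curves and over curves with a cuspidal plane
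projection \cite{H3,F,M}, certain simplicial toric varieties \cite{BMT}, and
certain determinantal ideals \cite{V}. The bound of $N-2$ equations in \cite{L2}
is for affine sets that are already locally complete intersections.

We show that ara\,$P=N-2$ for all two-dimensional primes as soon as $N\geq5$.
The ring $R/P$ need not be graded, normal or Cohen--Macaulay. The case $N=4$ is
not settled here.

The method resembles the treatment of polygons by Barile and Terai \cite{BT}.
They adjoin one variable at a time and obtain the new equation from a resultant.
They choose exponents that add up to a power of $p$, so that Frobenius splits
the resultant into a pure power and a remainder lying in a prescribed ideal. We
start from a hypersurface in three variables and adjoin two more. In the first
step the resultant of the new equations is the square of the old one. In the
second step a sum of exponents is made equal to a power of $p$, and a
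similar splitting yields the new coordinate. We also use Valla's
symmetric determinants \cite{V} and the Frobenius descent of \cite{CN,M}.
Proposition \ref{exchange} is an inseparable version of the familiar argument
for the uniqueness of embeddings in high codimension \cite{S}.

Let $\Omega$ be an algebraic closure of $K((t))$, with its absolute value. Power
series can be evaluated at tuples of elements of $\Omega$ of absolute value
less than $1$. A {\it point} of the spectrum of $K[[t_1,\dots,t_N]]/I$ is such a
tuple annihilating $I$. Every non-maximal prime is an intersection of
one-dimensional primes, so a closed set is determined by its points. For a
finite morphism the image is closed, and the points over a given point are the
geometric points of its fibre. A morphism between such spectra is finite if the
only point over the origin is the origin. We often use that a $K$-vector space
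is not a finite union of proper affine subspaces.

\begin{lemma}\label{descent}
Let $C\to B$ be a finite homomorphism of quotients of power series rings over
$K$. Suppose that $b\in B$ has equal values at any two points with the same
image. Then $b^q$ lies in the image of $C$ for all large $q$.
\end{lemma}
\demo We may assume that $B$ is reduced, that $C\subset B$, and that $B=C[b]$.
Then $\Spec B\to\Spec C$ is injective on points. It is therefore radicial,
because two geometric points over a prime $\mathfrak q$ would persist over a
dense open subset of $V(\mathfrak q)$. The supports of the $C$-modules
$C[b^q]/C$ decrease with $q$, so they stabilize. Suppose that the stable support
has a minimal prime $\mathfrak q$, and take $q$ large. The ring
$C[b^q]_{\mathfrak q}$ is local, and its residue field is purely inseparable
over that of $C_{\mathfrak q}$. Hence some $b^{qq'}$ is the sum of an element of
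$C_{\mathfrak q}$ and an element $\nu$ of the maximal ideal of
$C[b^q]_{\mathfrak q}$. As $(C[b^q]/C)_{\mathfrak q}$ has finite length, all
high powers of $\nu$ lie in $C_{\mathfrak q}$. A further power of Frobenius thus
sends $b$ into $C_{\mathfrak q}$, a contradiction.
\par\medskip\noindent
In particular, let $\Phi$ be a finite endomorphism of
$\Spec K[[t_1,\dots,t_N]]$ that is bijective on points. Equations can be pulled
back by $\Phi$, and their Frobenius powers descend. Therefore
\begin{equation}\label{invariance}
\text{a closed set $Y$ is defined by $k$ equations if and only if $\Phi(Y)$ is.}
\end{equation}

\section{The two-step construction}

Let $(A,\m)$ be a two-dimensional complete local domain with coefficient field
$K$. Let $\bar A$ be its normalization, and set $X=\Spec A$ and
$\bar X=\Spec\bar A$. A tuple $(a_1,\dots,a_N)$ of elements of $\m$ is called
{\it separating} if it is injective on the points of $X$. It then defines a
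finite morphism. We call it {\it good} if, in addition, its image is defined by
$N-2$ equations. We shall construct one good tuple of length $5$, and then
deduce that all separating tuples of length at least $5$ are good.

We first list the data needed; their existence is proved later. Let $x,y$ be a
system of parameters such that the fraction field of $A$ is separable, of degree
$d\geq3$, over that of $K[[x,y]]$. Let $z_0\in A$ generate this extension, with
minimal polynomial $m_0\in K[[x,y]][Z]$. Let $\p,\p_1,\dots,\p_k$, with
$k\geq1$, be the minimal primes of $xA$. Set $\Gamma=V(\p)$, $\Gamma_j=V(\p_j)$
and $\Gamma'=\bigcup_j\Gamma_j$. The ring $\mathcal O=K((y))[[x]]$ is the
completion of $K[[x,y]]_{(x)}$, and
$$A\otimes_{K[[x,y]]}\mathcal O=A'\times A'',\qquad
A'=\widehat{A_{\p}},\qquad A''=\prod_j\widehat{A_{\p_j}}.$$
These two factors are free over $\mathcal O$, say of ranks $e$ and $r$, so that
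$d=e+r$. Remove the highest possible power of $x$ from the discriminant of
$m_0$, put $x=0$, and let $D$ be the order in $y$ of the result. Finally let
$w\in\m$, and let $\ell$ be a positive integer. We assume the following.
\begin{list}{}{}
\item[(I)] The function $y$ is injective on $\Gamma$, and the pair $(y,w)$ is
injective on $\Gamma'$. The element $z_0$ is a unit of $A_{\p}$. For each $j$,
the element $x^{\ell}/z_0$ is a unit of $A_{\p_j}$ with the same residue as $w$.
\item[(II)] In every fibre of $(x,y)$ with $x\neq0$, either $z_0$ is injective,
or the fibre has $d$ points and exactly one pair of them is not separated by
$z_0$.
\item[(III)] $3D<e\beta$, where
$\beta=\min_j\ord_{\Gamma_j}w/\ord_{\Gamma_j}y$ and the orders are taken on the
normalizations of the curves.
\item[(IV)] There are arbitrarily large integers $\kappa$ such that
\begin{equation}\label{n}
\kappa'=\kappa+\ell\ \text{ is even},\qquad
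n=\kappa e+\kappa'r\ \text{ is a power of }p.
\end{equation}
\end{list}
We shall use the projection $(x,y,z)$, where $z=x^{\kappa}z_0$ and $\kappa$ is
large. It identifies the pairs occurring in (II), and it collapses
$\Gamma\cup\Gamma'$ onto the $y$-axis. The first new variable undoes the former
identifications, and the second one undoes the latter.

\medskip
We begin by putting $m_0$ into a normal form over the principal ideal domain
$\Lambda=K[[x,y]][1/x]$. The function $z_0$ fails to be injective on the fibres
over only finitely many primes of $\Lambda$. Choose for each of them a generator
$\pi$ that is irreducible in $K[[x,y]]$. By (II), the free $\Lambda$-algebra
$A[1/x]$ is \'etale over $\pi$. So the roots of $m_0$ lie in an unramified
Galois extension of the completed local ring $\Lambda_{\pi}$, and exactly two of
them, $z_1$ and $z_2$, are congruent. Let $k_\pi$ be the order of $z_1-z_2$, and
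set $\Delta=\prod\pi^{k_\pi}$. Since $\Delta^2$ divides the discriminant,
\begin{equation}\label{Delta}
2\ord_y\Delta(0,y)\leq D.
\end{equation}
The Galois group preserves $\{z_1,z_2\}$. Hence $z_1$ is congruent modulo
$\Delta$ to some $\zeta\in\Lambda_\pi$; for $p\neq2$ we take
$\zeta=(z_1+z_2)/2$. With $v=Z-\zeta$ we get
$$(Z-z_1)(Z-z_2)=v^2+b\Delta v+a_0\Delta^2,$$
where $b,a_0\in\Lambda_\pi$, the element $b^2-4a_0$ is a unit, and $b=0$ if
$p\neq2$. By the Chinese remainder theorem, we may choose
$\zeta,b,a_0\in\Lambda$ so that this identity holds modulo $\Delta^3$ for all
$\pi$ at once, still with $b=0$ if $p\ne2$. Division of $m_0$ by the right-hand
side leaves a remainder divisible by $\Delta^3$. Thus
$m_0=cv(v+b\Delta)+a\Delta^2$, where $a,c\in\Lambda[Z]$, the polynomial $c$ is
monic of degree $d-2$, and $\deg a\leq d-2$. Moreover $c$ and $b^2c-4a$ are
units modulo $(v,\Delta)$.

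The minimal polynomial of $z$ is $m=x^{\kappa d}m_0(Z/x^{\kappa})$. Replace
$\zeta,b,c,a$ by $x^{\kappa}\zeta$, $x^{\kappa}b$,
$x^{\kappa(d-2)}c(Z/x^{\kappa})$, $x^{\kappa d}a(Z/x^{\kappa})$, respectively,
keeping their names. Then
\begin{equation}\label{normal}
m=cv(v+b\Delta)+a\Delta^2,\qquad v=Z-\zeta.
\end{equation}
Fix $\kappa\geq\ell$ satisfying (\ref{n}), and so large that all these elements
lie in $S=K[[x,y,Z]]$, with $\zeta\equiv b\equiv a\equiv0$ and $c\equiv Z^{d-2}$
modulo $x$. We call the points with $v=\Delta=0$ and $x\neq0$ the {\it nodes}.
Over a node $X$ has two points, at both of which it is normal. Over any other
point of $V(m)$ with $x\neq0$, it has one.

Let $\Theta$ be a new variable. If $p\neq2$, set $v_1=v+\Delta^2$ and
$a_1=a-2cv_1+c\Delta^2$, so that $m=cv_1^2+a_1\Delta^2$, and define
$$\rho=2v_1\Delta,\qquad G=\rho\Theta-cv_1^2+a_1\Delta^2,\qquad H=\Theta^2+a_1c.$$
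As in \cite{V}, these are the determinant and, up to sign, a principal minor of
a symmetric $3\times3$ matrix. If $p=2$, define
$$\rho=\Delta^2,\qquad G=\rho\Theta-cv^2,\qquad H=(\Theta+a)^2+b^2c\Theta.$$
In both cases the resultant of $G$ and $H$ with respect to $\Theta$ is $m^2$:
\begin{equation}\label{resultant}
\rho^2H\equiv m^2\pmod G.
\end{equation}
The series $\rho_0=\rho(0,y,0)$ is non-zero, and by (\ref{Delta})
\begin{equation}\label{rho}
\ord_y\rho_0\leq 3D/2.
\end{equation}
Let $\theta$ be the root of $G(x,y,z,\Theta)$ in the fraction field of $A$. By
(\ref{resultant}) it is a root of $H$, so it lies in the maximal ideal of
$\bar A$.

\begin{proposition}\label{first}
The image of $\bar X$ under $(x,y,z,\theta)$ is $V(G,H)$. Two points of $\bar X$
with $x\neq0$ have the same image in $V(G,H)$ if and only if they have the same
image in $X$.
\end{proposition}
\demo By (\ref{resultant}), $V(G,H)$ maps to $V(m)$, and this map is finite
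because $H$ is monic. Over a point with $\rho\neq0$, the equation $G=0$
determines $\Theta$. Over a point with $\Delta=0$ and $v\neq0$, it gives $c=0$,
and then $H$ has a single root. If $p\neq2$, $v_1=0$ and $\Delta\neq0$, it gives
$a_1=0$, and again $H$ has a single root. The remaining points are the nodes and
possibly the origin. At a node $G$ vanishes identically, and $H$ has two
distinct roots because $c(b^2c-4a)\neq0$. Over the origin $\Theta=0$.

All components of $V(G,H)$ have dimension at least $2$, so they dominate the
irreducible surface $V(m)$. Since the generic fibre is one point, $V(G,H)$ is
irreducible, and it is the image of $\bar X$. In particular $\theta$ separates
the two points of $\bar X$ over each node. Elsewhere on $x\neq0$, both $X$ and
$V(G,H)$ have one point over each point of $V(m)$. The claim follows.
\par\medskip

We turn to the second variable. Consider the roots of $m$ in an algebraic
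closure of $K((y))((x))$. By (I), $e$ of them have $x$-order $\kappa$, and the
other $r$ have $x$-order $\kappa'$. For the latter, let $w_1,\dots,w_r$ be the
residues of $x^{\kappa'}/z$. They are algebraic over $K((y))$, and
$\ord_yw_i\geq\beta$. Set
$$\mu=m(x,y,0)/x^n\in K[[x,y]],\qquad \mu_0=\mu(0,y)\neq0.$$
Give $x,y,Z$ the weights $1,0,\kappa'$. Then $m$ has order $n$, and its initial
form is $\mu_0x^n\prod_i(1-w_iZ/x^{\kappa'})$. Writing $\eta=x^{\kappa'}/Z$, we
obtain
\begin{equation}\label{expansion}
\frac{m^{\kappa'}}{Z^n}=\sum_{j=0}^nc_j\eta^j,\qquad c_j\in S,\quad
c_n=\mu^{\kappa'},
\end{equation}
where
\begin{equation}\label{initial}
\sum_{j=0}^nc_j(0,y,0)\eta^j=
\mu_0^{\kappa'}\eta^{\kappa e}\prod_{i=1}^r(\eta-w_i)^{\kappa'}.
\end{equation}
Let $F(\eta)\in K((y))[\eta]$ be the polynomial (\ref{initial}) divided by
$\rho_0^{\kappa'}$. Write its leading coefficient as $\lambda^n$, with $\lambda$
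algebraic over $K((y))$. As a polynomial in $\lambda\eta$, it is monic of degree
$n$, with roots $0$ and $\lambda w_i$. Since $\kappa'/n\leq2/e$, we deduce from
(\ref{rho}) and (III) that
$$\ord_y(\lambda w_i)\geq\beta-\frac{\kappa'}n\ord_y\rho_0
\geq\beta-\frac{3D}e>0.$$
Hence its non-leading coefficients have order at least some $\epsilon_0>0$.

Now we apply Frobenius. The polynomial $(F-\lambda^n\eta^n)^q$ has degree at
most $q(n-1)$, and its coefficients with respect to $\lambda\eta$ have order at
least $q\epsilon_0$. Repeated division by $F$ gives
\begin{equation}\label{split}
F^q=(\lambda\eta)^{nq}+\sum_{i,j}\gamma_{ij}\,\eta^jF^i,\qquad
0\leq j<n,\quad 0\leq i\leq q(n-1)/n,
\end{equation}
where $\gamma_{ij}\in K((y))$ and
$\ord_y\gamma_{ij}\geq q\epsilon_0+j\ord_y\lambda$. Set $B=y\mu^{\kappa'+1}$ and
$B_0=B(0,y)$. Fix $q\geq n$ so large that all
$\gamma'_{ij}=\gamma_{ij}/(y\mu_0B_0^j)$ lie in $K[[y]]$. With two auxiliary
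variables $s$ and $\psi$, define
\begin{align*}
\xi&=y\mu\sum_{i,j}\gamma'_{ij}\,\psi^js^i,\\
E&=\psi^n+y\mu\Big(\sum_{j=0}^{n-1}B^{n-j-1}c_j\psi^j-B^{n-1}\rho^{\kappa'}s\Big).
\end{align*}
Where $B\neq0$, the equation $E=0$ says that
$\sum_jc_j(\psi/B)^j=\rho^{\kappa'}s$. Let $W$ be the closed subscheme of
$\Spec K[[x,y,Z,\Theta,s,\psi]]$ defined by
\begin{equation}\label{W}
G=0,\qquad Z^ns=H^{\kappa'/2},\qquad Z\psi=Bx^{\kappa'},\qquad E=0.
\end{equation}
For $Z\neq0$ the last equation follows from the others, by (\ref{resultant}) and
(\ref{expansion}). Let $\Phi:W\to\Spec K[[x,y,Z,\Theta,U]]$ be the morphism
that keeps the first four coordinates and sets $U=s^q-\xi$.

Substitute $s=H^{\kappa'/2}/Z^n$ and $\psi=Bx^{\kappa'}/Z$ in
$Z^{nq}(s^q-\xi)$. Each term of $\xi$ has a denominator of degree at most
$(q+1)(n-1)<nq$ in $Z$. So the result is a power series $\varphi$ in
$x,y,Z,\Theta$, and
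$$\varphi\equiv H^{q\kappa'/2}\pmod Z.$$
Set $G'=Z^{nq}U-\varphi$.

\begin{proposition}\label{second}
The morphism $\Phi$ is finite, and it maps the points of $W$ bijectively onto
those of $V(G,G')$.
\end{proposition}
\demo A point of $W$ with $Z\neq0$ is determined by its first four coordinates,
and its image satisfies $G'=0$. At a point with $Z=0$ we have $H=0$. Hence the
image again satisfies $G'=0$, and $x^n\mu=m=0$. There are two cases. If
$y\mu=0$, then $E=0$ gives $\psi=0$, and
\begin{equation}\label{case1}
U=s^q.
\end{equation}
If $y\mu\neq0$, then $x=0$. Putting $\eta=\psi/B_0$, we get $s=F(\eta)$ from
$E=0$, and (\ref{split}) gives
\begin{equation}\label{case2}
U=(\lambda^n\eta^n)^q.
\end{equation}
Because $n$ is a power of $p$, in both cases the image determines $s$ and
$\psi$. Thus $\Phi$ is injective on points, and therefore finite.

The set $V(G,G',Z)=V(G,H,Z)$ is the product of a curve with the $U$-axis, whereas
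all components of $V(G,G')$ have dimension at least $3$. As the image of $\Phi$
is closed, it suffices to lift a point of $V(G,G')$ with $Z\neq0$. Define
$s,\psi\in\Omega$ by (\ref{W}). Then $U=s^q-\xi$, and we must show that
$|s|,|\psi|<1$. Since $|y\mu|<1$, the equation $E=0$ implies
$|\psi|^n<\max(1,|s|)$. If $|s|\geq1$, then
$$|\xi|<|s|^{(q+1)(n-1)/n}\leq|s|^q,$$
so that $|U|=|s|^q\geq1$, which is false. Hence $|s|<1$, and then $|\psi|<1$.
\par\medskip

By Lemma \ref{descent}, there is $H'\in K[[x,y,Z,\Theta,U]]$ such that
$H'\circ\Phi=s^{q'}$ for some $q'$. The element $Bx^{\kappa'}/z$ of the fraction
field of $A$ is a root of $E$ for $s=0$. So it lies in the maximal ideal of
$\bar A$. Together with $x,y,z,\theta$ and $s=0$, it defines a morphism
$\bar X\to W$. Let $u\in\bar A$ be the pull-back of $s^q-\xi$.

\begin{proposition}\label{good}
If {\rm (I)--(IV)} hold, then $A$ has a good tuple of length $5$.
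\end{proposition}
\demo By Proposition \ref{second}, $V(G,G',H')$ is the image of $W\cap V(s)$.
By Proposition \ref{first}, its part with $Z\neq0$ comes from $\bar X$. Its part
with $Z=0$ has dimension at most $1$, because $W\cap V(s,Z)$ is finite over the
curve $V(G,H,Z)$ in four-space. All its components have dimension at least $2$.
Therefore $V(G,G',H')$ is the image of $\bar X$ under $\Psi=(x,y,z,\theta,u)$.

We claim that two points of $\bar X$ have the same image under $\Psi$ exactly
when they have the same image in $X$. For $x\neq0$, the value of $u$ is
determined by the other four coordinates: use $G'$ if $z\neq0$, and
(\ref{case1}) if $z=0$. So here the claim follows from Proposition \ref{first}.
The only point with $x=y=0$ is the origin. If $x=0$ and $y\neq0$, then
$z=\theta=0$, and $u$ is given by (\ref{case2}), where $\eta$ is the value of
$x^{\kappa'}/z$. By (I), this value is $0$ over $\Gamma$, and it is the non-zero
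value of $w$ over $\Gamma'$. The injectivity statements in (I) now prove the
claim.

By Lemma \ref{descent}, suitable $p$-power powers $\theta^{q'},u^{q'}$ lie in
$A$. The tuple $(x,y,z,\theta^{q'},u^{q'})$ is separating, and it is good by
(\ref{invariance}).
\par\medskip\noindent
Two tasks remain:
\begin{list}{}{}
\item[(a)] to find data satisfying (I)--(IV) for an arbitrary $A$;
\item[(b)] to pass from one good tuple to the given embedding.
\end{list}

\begin{proposition}\label{data}
Data satisfying {\rm (I)--(IV)} exist.
\end{proposition}
\demo We reuse some letters from the construction above.

{\it Choice of auxiliary functions.} Let $\p$ be a prime of height one such that
$A_\p$ is regular, and let $K[[\tau]]$ be the normalization of $A/\p$. Choose
$x\in\p$ that generates $\p A_\p$ and lies in some other prime of height one.
This defines $\Gamma$, $\Gamma'$ and the $\p_j$. Choose $y_0\in\p$, outside all
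$\p_j$, such that the residue $\chi\in K((\tau))$ of $y_0/x$ is not a $p$-th
power. Only finitely many proper subspaces of $\p$ have to be avoided.

Let $L$ be the fraction field of $A$. An element of $L^p(x)\cap A_\p$ has a
$p$-th power as its residue, so $y_0\notin L^p(x)$. Since $[L:L^p]=p^2$, we get
$L=L^p(x,y_0)$. Hence $L$ is separable over the fraction field of $K[[x,y_0]]$.
The same holds after adding a $p$-th power to $y_0$, provided that we still have
a system of parameters.

The curve $\Gamma'$ has finitely many geometric points over $K((y_0))$. Choose
$w_0\in\m$ that separates them and vanishes at none of them. Then $(y_0,w_0)$ is
injective on $\Gamma'$.

The next choice is the essential use of the irreducibility of $X$. By the
Hartshorne--Lichtenbaum theorem (\cite{H2}, Theorem 3.1), a complete local domain
of dimension $2$ satisfies $H^2_\p(M)=0$ for all modules $M$ whenever
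$\dim A/\p>0$. Hence $X\setminus\Gamma$ is affine. On it, $V(w_0)$ and $\Gamma'$
are disjoint. So some regular function on $X\setminus\Gamma$ restricts to
$1/w_0$ on $\Gamma'$. Multiplying it by a large power $x^l$, we obtain $f\in A$
such that $f/x^l$ is a unit with residue $1/w_0$ in every $A_{\p_j}$. After
adding an element of $x^{l+1}A$, we may assume that $f$ generates $L$ over the
fraction field of $K[[x,y_0]]$.

Let $r$ be the rank of $A''$ over $K((y_0))[[x]]$. The characteristic polynomial
of $f$ on $A''$ has a non-zero discriminant. Let $C\geq l$ be an integer bounding
its $x$-order, and let $D_0$ be the $y_0$-order of its leading coefficient. The
ideal $A\cap\bigcap_jx^{C+4}A_{\p_j}$ has a non-zero image in $A/\p$. So it
contains an element $g$ whose image is $\tau^q$, for some $q$.

All these choices are now fixed. For a large power $e$ of $p$, set
$$y=y_0+g^{e/q},\qquad w=w_0^e.$$
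On $\Gamma$ we have $y=\tau^e$, so $y$ is injective there and $A'$ has rank $e$.
On $A''$ we have $y\equiv y_0$ modulo $x^{C+1}$. So $A''$ still has rank $r$,
and the discriminant of $f$ on $A''$ keeps its leading term. Moreover
$\beta=e\beta_0$, with $\beta_0>0$ independent of $e$.

{\it The exponents.} Assume $e>q+r$. The interval $(2q,4e)$ is then longer than
$2d$. Thus for every power $n_1$ of $p$ there is an integer $k_1$ such that
$$\epsilon=2k_1d-n_1-le\in(2q,4e).$$
Fix a value of $\epsilon$ that occurs for infinitely many $n_1$, and set
$\ell=\epsilon+le$. For these $n_1$, put $\kappa'=2ek_1$ and
$\kappa=\kappa'-\ell=n_1-2k_1r$. Then $\kappa e+\kappa'r=en_1$, and $\kappa$ tends
to infinity with $n_1$. This is (IV). Set
$$z^*=g^e+x^{\epsilon}f^e.$$
Since $\ell<(C+4)e$, condition (I) holds for $z^*$.

{\it The discriminant.} Write a non-zero element of an algebraic closure of
$K((y))((x))$ as $x^{\nu_1}$ times a unit, and let $\nu_2$ be the $y$-order of
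the residue of that unit. There are $d$ embeddings of $A$ in this field over
$K[[x,y]]$. Of these, $e$ factor through $A'$ and $r$ through $A''$. For an
ordered pair of distinct embeddings, let $\delta h$ denote the difference of the
two images of $h$. We compute the sum of $\nu_2(\delta z^*)$ over all such pairs.

Suppose first that both embeddings factor through $A'$. Lift $\tau$ to $A'$.
Then $A'=\mathcal O[\tau]$, so $\delta\tau\neq0$, and $\delta\tau$ divides
$\delta h$ for all $h\in A'$. Also $\nu_1(\delta\tau)>0$, as the residue
extension is purely inseparable. We have $g=\tau^q+xg_1$ and $y=\tau^e+xy_1$,
where $g_1,y_1\in A'$ and $y_1$ has residue $\chi$. Express $y_1$ as a polynomial
in $\tau$ over $\mathcal O$. Then $\delta y_1/\delta\tau$ has residue
$d\chi/d\tau\neq0$; let $b_0$ be the $\tau$-order of this derivative. From
$\delta y=0$ we get $(\delta\tau)^{e-1}=-x\,\delta y_1/\delta\tau$, whence
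$$\nu_1(\delta\tau)=\frac1{e-1},\qquad \nu_2(\delta\tau)=\frac{b_0}{e(e-1)}.$$
Since $q<e$, the leading term of $\delta g$ is that of $(\delta\tau)^q$. Since
$eq/(e-1)\leq2q<\epsilon$, the leading term of $\delta z^*$ is that of
$(\delta\tau)^{qe}$. These $e(e-1)$ pairs contribute $eqb_0$.

If exactly one embedding factors through $A'$, the leading term of $\delta z^*$
is that of $\pm\tau^{qe}$. These $2er$ pairs contribute $2erq$.

If both factor through $A''$, then $\nu_1(\delta f)\leq C$, while
$\nu_1(\delta g)\geq C+4$. As $\epsilon<4e$, the leading term of $\delta z^*$ is
that of $x^\epsilon(\delta f)^e$. These pairs contribute $eD_0$.

In particular $z^*$ generates $L$, and for $z^*$ we have
$$D=e(qb_0+2rq+D_0).$$
The factor in parentheses does not depend on $e$, and $e\beta=e^2\beta_0$. So
(III) holds once $e$ is large. We fix such an $e$. For $M$ large, adding an
element of $x^MA$ to $z^*$ changes none of the leading terms considered, and so
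preserves (I) and (III).

{\it Condition {\rm (II)}.} Let $\Lambda'$ be the integral closure of $\Lambda$
in a Galois closure of $L$. It is a Dedekind domain. Let
$\sigma_1,\dots,\sigma_d:A\to\Lambda'$ be the embeddings over $K[[x,y]]$, and set
$\delta_{ij}=\sigma_i-\sigma_j$. The geometric points of the fibre at a maximal
ideal $\mathfrak P$ of $\Lambda'$ are the reductions of the $\sigma_i$. Only
finitely many pairs of distinct points in a common fibre are not separated by
$z^*$. Choose $h\in x^MA$ that separates all these pairs and satisfies
\begin{equation}\label{cross}
\delta_{ij}z^*\,\delta_{i'j'}h-\delta_{i'j'}z^*\,\delta_{ij}h\neq0
\end{equation}
for any two distinct two-element sets $\{i,j\}$ and $\{i',j'\}$. By the linear
independence of the $\sigma_i$, this again excludes finitely many proper
subspaces.

Consider the finitely many $\mathfrak P$ that contain one of the elements
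(\ref{cross}), or at which two of the $\sigma_i$ agree. For all but finitely many
$\alpha\in K$, the function $z_0=z^*+\alpha h$ is injective on the fibres at
these $\mathfrak P$. At any other $\mathfrak P$ the fibre has $d$ points. If two
different pairs of them were not separated by $z_0$, the corresponding element
(\ref{cross}) would lie in $\mathfrak P$. This proves (II).
\par\medskip\noindent
Task (b) is the only place where we need $N\geq5$.

\begin{proposition}\label{exchange}
Let $N\geq5$. If one separating tuple of length $N$ is good, then all of them
are.
\end{proposition}
\demo Goodness is preserved by invertible linear changes of a tuple. Suppose that
$(a_1,\dots,a_{N-1})$ is separating. By Lemma \ref{descent}, every $a_N\in\m$
satisfies $a_N^q=h(a_1,\dots,a_{N-1})$ for some $q$ and some power series $h$.
Apply (\ref{invariance}) to
$$(t_1,\dots,t_N)\mapsto(t_1,\dots,t_{N-1},t_N^q-h(t_1,\dots,t_{N-1})).$$
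It follows that $(a_1,\dots,a_N)$ is good if and only if
$(a_1,\dots,a_{N-1},0)$ is. Hence an entry can be changed at will as long as the
other entries are separating.

Now let $\mathbf a$ and $\mathbf b$ be separating tuples of length $N$. The
points of the four-dimensional scheme $\Spec A\widehat\otimes_KA$ are the pairs
of points of $X$. The differences $a_i\otimes1-1\otimes a_i$ define the diagonal,
and so do the differences of the $b_i$. Choose successively four independent
linear combinations $a'_1,\dots,a'_4$ of $\mathbf a$, and then four independent
linear combinations $b'_1,\dots,b'_4$ of $\mathbf b$. At each stage, consider the
zero sets of the differences of all subsets of the elements already chosen. We
require that the new difference vanish on none of their components, except those
contained in the diagonal. This excludes finitely many proper subspaces.

Each equation then lowers the dimension outside the diagonal. So any four of the
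eight elements form a separating tuple. Thus $\mathbf a$ is good if and only if
$(a'_1,\dots,a'_4,0,\dots,0)$ is, and similarly for $\mathbf b$. Since there is a
fifth place, we can insert $b'_1$ and delete $a'_1$, then insert $b'_2$ and
delete $a'_2$, and so on. This proves the claim.
\par\medskip\noindent
A good tuple remains good when zeros are appended. For $A=R/P$, the images of the
variables form a separating tuple. Propositions \ref{good}, \ref{data} and
\ref{exchange} therefore give our main result.

\begin{theorem}\label{main}
Let $K$ be an algebraically closed field of positive characteristic, and let
$N\geq5$. Every prime ideal $P$ of $R=K[[t_1,\dots,t_N]]$ with $\dim R/P=2$ is a
set-theoretic complete intersection.
\end{theorem}

\section{Some consequences}

The existence of a good tuple of length $5$ is a statement about the ring $A$
alone. Together with Lemma \ref{descent}, it reads as follows.

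\begin{corollary}
Let $A$ be a two-dimensional complete local domain with coefficient field $K$.
There are a complete intersection $C=K[[t_1,\dots,t_5]]/(f_1,f_2,f_3)$ of
dimension two and a finite homomorphism $C\to A$ whose kernel is nilpotent and
whose image contains $A^q$ for some $q$.
\end{corollary}

\noindent
So every irreducible formal surface singularity over $K$ is universally
homeomorphic to a complete intersection. Theorem \ref{main} also applies to
algebraic surfaces in the \'etale topology.

\begin{corollary}
Let $Y$ be a surface in a smooth $K$-variety of dimension $N\geq5$. Suppose that
$Y$ is analytically irreducible at a closed point, as is the case when it is
normal there. Then, in an \'etale neighbourhood of this point, $Y$ is the zero
set of $N-2$ regular functions.
\end{corollary}
\demo Let $g_1,\dots,g_k$ generate the ideal of $Y$ at the point. By Theorem
\ref{main}, for some $M$ the system
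$$g_j^M=\sum_{i=1}^{N-2}b_{ji}\sum_{l=1}^ka_{il}g_l\qquad(j=1,\dots,k)$$
has a solution $(a_{il},b_{ji})$ in the completed local ring. By Artin's
approximation theorem \cite{A}, a polynomial system over the local ring of a
variety that is solvable in the completion is solvable in an \'etale
neighbourhood. There the functions $\sum_la_{il}g_l$ define $Y$.
\par\medskip\noindent
For a two-dimensional prime $P\subset K[[t_1,\dots,t_4]]$, we obtain that
$P+(t_5)$ is a set-theoretic complete intersection in $K[[t_1,\dots,t_5]]$. We
have not proved this for $P$ itself. Nor does the proof cover reducible surfaces
with connected punctured spectrum, such as the cones over polygons treated in
\cite{BT}: for these, the complement of an irreducible curve need not be affine.

\end{document}
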